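\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\tv[1]{\left\lVert#1\right\rVert_{\mathbb{TV}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\mathsf{d}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Abrupt Convergence for Lattice Systems]{Abrupt Convergence for Stochastic Perturbations of Lattice Systems: the Gaussian Profile}
\author{Claude}
\date{Autonomous unpublished manuscript}
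\keywords{Cut-off Phenomenon, Total Variation Distance, Langevin Dynamics, Glauber Dynamics, Logarithmic Sobolev Inequality.}

\begin{document}

\begin{abstract}
We consider interacting one dimensional diffusions in a possibly non-convex potential, indexed by the discrete torus of side $n$ in dimension $d$. We also consider Langevin and Glauber dynamics with compact spins. Assuming the logarithmic Sobolev inequality which expresses strong spatial mixing, we prove profile cut-off in total variation at the time $\frac{d}{2\lambda}\ln n$, where $\lambda$ is the limit of the spectral gaps. The window is $1/\lambda$, and the profile is always the distance between two Normal distributions of variance one. The proof uses no convexity, no monotonicity and no smallness of the interaction. It applies to the double well potential and to the Ising model in their whole high temperature phase, in every dimension.
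\end{abstract}

\maketitle

\section{Introduction}

Many large Markov processes stay far from equilibrium for a long time and then reach it during a much shorter period. This is the \emph{cut-off phenomenon} of D. Aldous \& P. Diaconis \cite{AD}. Let $\dist_n(t)$ be the total variation distance to equilibrium of the $n$-th process at time $t$. Let $t_n\to+\infty$ and $w_n=o(t_n)$. We use the terminology of J. Barrera \& B. Ycart \cite{BY}.

\begin{definition}[Window Cut-Off]
There is window cut-off at $(t_n,w_n)$ when $\liminf_n\dist_n(t_n-bw_n)\to1$ and $\limsup_n\dist_n(t_n+bw_n)\to0$ as $b\to+\infty$.
\end{definition}

\begin{definition}[Profile Cut-Off]
A window cut-off is a profile cut-off, with profile $G$, when $\dist_n(t_n+bw_n)\to G(b)$ for every $b\in\R$.
\end{definition}

G. Barrera \& M. Jara \cite{BJ} studied one particle, $dx_t=-V'(x_t)dt+\sqrt\epsilon\,dW_t$, in a uniformly convex potential with minimum at zero. As $\epsilon\to0$ they found profile cut-off at the time $\frac{1}{2V''(0)}\ln\frac1\epsilon$, with window $1/V''(0)$ and a profile of the form
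\begin{equation}\label{profile}
G(b)=\tv{\N(c_*e^{-b},1)-\N(0,1)},\qquad c_*\neq0 .
\end{equation}
They treated any fixed dimension in \cite{BJ2}. For a double well they obtained only a local statement, since a single particle changes well at a random time.

\textit{Is the profile \eqref{profile} universal?} The question is most natural for large systems of interacting particles. There the inverse of the volume takes the place of $\epsilon$, because it is the variance of the noise felt by a spatial average. Each particle, however, feels a noise of order one and visits all the wells, so the equation cannot be linearized.

For independent particles, \eqref{profile} comes from the central limit theorem; see P. Diaconis, R. Graham \& J. Morrison \cite{DGM}, and \cite{BLY} for cut-off in general products. H. Lacoin \cite{La} obtained a profile of this form for the exclusion process on the circle. For Gibbs measures on lattices, the closest results are those of E. Lubetzky \& A. Sly. In \cite{LS1} they proved cut-off for the Ising model under strong spatial mixing, at the time $\frac d{2\lambda}\ln n$ and with a window $O(\ln\ln n)$. That proof uses monotonicity. In \cite{LS2} they reached non-monotone models, such as the Potts model, at sufficiently high temperature. In \cite{LS3} they obtained a window $O(1)$ for the Ising model above the critical temperature, around a time defined implicitly by the magnetization. These works concern discrete spins and do not give the profile. For diffusions, J. Salez \cite{Sa} found a general criterion for cut-off under non-negative curvature, which here means convexity. Further criteria appear in \cite{Pe,PS}. Such criteria establish cut-off without locating it.

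We prove that \eqref{profile} holds, with cut-off time exactly $\frac d{2\lambda}\ln n$, for translation invariant Langevin and Glauber dynamics of finite range which satisfy a uniform logarithmic Sobolev inequality. As far as we know, the profile and the absence of a $\ln\ln n$ correction are new even for the Ising model in dimension $d\geq2$. For non-convex diffusions and for non-monotone discrete models, we do not know an earlier proof of cut-off itself under this hypothesis.

The main idea is simple. We cut the torus into boxes separated by thin corridors. By the logarithmic Sobolev inequality, the relative entropy which is not visible in the boxes is bounded by the entropy production in the corridors. For a good position of the grid, this is a tiny fraction of the total production. Hence the invisible entropy is dissipated almost instantly, and the boxes, which are nearly independent, become a sufficient statistic. The same mechanism shows that the slowest eigenfunction is essentially a sum of local functions, and this gives $c_*\neq0$.

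Several ingredients are borrowed. The comparison with a product of small tori, and its use to prove that the spectral gaps converge, come from \cite{LS1}. Combining the chain rule for entropy with conditional logarithmic Sobolev inequalities is the basis of the methods of \cite{LY,GOVW}. The one-particle nature of the slowest modes was established at very high temperature by R. Minlos \cite{Mi}. The use of the theorems of Girsanov and Pinsker to compare two diffusions follows \cite{BJ}.

Section \ref{sec:model} introduces the models and the two main theorems. Section \ref{sec:dec} studies a decoupled approximation. Section \ref{sec:int} removes the corridors. Section \ref{sec:lin} identifies the constant $c_*$ and finishes the proof. Section \ref{sec:dw} treats the double well potential and other examples. The three appendices contain facts on distances between measures, basic estimates on the dynamics, and the results that we quote.

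\section{Stochastic Perturbations: Lattice Case}\label{sec:model}

Fix $d\geq1$ and $\epsilon>0$. Let $\Lambda_n=(\mathbb Z/n\mathbb Z)^d$, with the $\ell^\infty$ distance, and let $B(i,\ell)$ denote its closed balls. A configuration is a point $x\in\mathbb S^{\Lambda_n}$, and $\tau_ix$ is its translate by $i$. Let $\Psi$ be a real function of finitely many spins. For $n$ large, define
\[
U(x)=\sum_{i\in\Lambda_n}\big(V(x_i)+\Psi(\tau_ix)\big),\qquad \pi_n(dx)\propto e^{-\frac2\epsilon U(x)}dx .
\]
We treat three kinds of dynamics at once.
\begin{itemize}
\item[$a)$] $\mathbb S=\R$. The functions $V$ and $\Psi$ are smooth, $\Psi$ has bounded second derivatives, and $V''(u)\geq au^2-1/a$ for some $a>0$. The process solves
\begin{equation}\label{sde}
dx_i(t)=-\partial_iU(x(t))\,dt+\sqrt\epsilon\,dW_i(t),\qquad i\in\Lambda_n,
\end{equation}
with independent standard Brownian motions $W_i$.
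\item[$b)$] $\mathbb S$ is a closed connected Riemannian manifold of positive dimension, $V$ and $\Psi$ are smooth, and the generator is $\frac\epsilon2\Delta-\nabla U\cdot\nabla$.
\item[$c)$] $\mathbb S$ is finite, with at least two points. At rate one, each spin is resampled from its conditional law under $\pi_n$ given the others (Glauber dynamics).
\end{itemize}
In each case the semigroup $P_t$ is reversible with respect to $\pi_n$. Its Dirichlet form is $\cE=\sum_i\cE_i$, where $\cE_i(g)=\frac\epsilon2\pi_n(|\nabla_ig|^2)$ in cases $a)$ and $b)$. In case $c)$, $\cE_i(g)$ is the mean conditional variance of $g$ given the spins other than $x_i$. We denote by $\lambda_n$ the spectral gap.

We write $\pi_n(f|A)$ for the conditional expectation given the spins in $A\subset\Lambda_n$, and $\Ent f=\pi_n(f\ln f)-\pi_n(f)\ln\pi_n(f)$.

\begin{definition}[Uniform Logarithmic Sobolev Inequality]
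The system satisfies \eqref{LS} if there is $\kappa<+\infty$ such that, for all large $n$, all $A\subset\Lambda_n$ and all $f\geq0$,
\begin{equation}\label{LS}\tag{LS}
\Ent f-\Ent\pi_n(f|A)\leq\kappa\sum_{i\notin A}\cE_i(\sqrt f).
\end{equation}
\end{definition}

The left side is the mean entropy of $f$ under the conditional measures given the spins in $A$. Thus \eqref{LS} is the integrated form of the usual logarithmic Sobolev inequality, uniform in the volume and in the boundary condition. For compact spins, that inequality is the well known equivalent of the strong spatial mixing condition of Dobrushin and Shlosman \cite{SZ}.

Let $\mu^x_t$ be the law at time $t$ of the process started at $x$. Let $\mathcal H$ denote relative entropy. We put
\[
\dist^x_n(t)=\tv{\mu^x_t-\pi_n},\qquad \dist_n(t)=\sup_x\dist^x_n(t),\qquad H^x_n(t)=\mathcal H(\mu^x_t|\pi_n).
\]
These functions do not increase with $t$.

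\begin{theorem}[General Case]\label{main}
Assume \eqref{LS}. Then $\lambda_n$ converges to some $\lambda\in\,]0,+\infty[$, and there is profile cut-off at
\[
t_n=\frac{d}{2\lambda}\ln n,\qquad w_n=\frac1\lambda .
\]
More precisely, there is a constant $c_*\in\,]0,+\infty[$ such that, for every $b\in\R$,
\begin{align*}
\lim_{n\to\infty}\dist_n(t_n+b/\lambda)&=\tv{\N(c_*e^{-b},1)-\N(0,1)},\\
\lim_{n\to\infty}\sup_xH^x_n(t_n+b/\lambda)&=\tfrac12c_*^2e^{-2b}.
\end{align*}
\end{theorem}

The constant $c_*$ is given in Proposition \ref{constant}. The Gaussian behavior is not special to the worst initial condition. For $h\geq0$ let
\[
\Gamma(h)=\tv{\N(\sqrt{2h},1)-\N(0,1)}=\operatorname{erf}(\sqrt h/2).
\]
This is the distance between two Normal distributions of variance one whose relative entropy is $h$.

\begin{theorem}[Arbitrary Initial Condition]\label{any}
Assume \eqref{LS} and let $\delta_n=1/\ln n$. Uniformly in $x$ and in $t\geq(\ln\ln n)^2$,
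\[
\Gamma\big(H^x_n(t+\delta_n)\big)-o(1)\leq\dist^x_n(t)\leq\Gamma\big(H^x_n(t-\delta_n)\big)+o(1).
\]
\end{theorem}

\begin{remark}
By \eqref{LS} with $A=\emptyset$ we have $H_n^x(t+b)\leq e^{-b/\kappa}H_n^x(t)$ for $b\geq0$. Hence every sequence of initial conditions has window cut-off, with window $1$, at the time when $H^x_n=1$, provided that this time is at least $2(\ln\ln n)^2$.
\end{remark}

From now on we assume \eqref{LS}. The letters $c$ and $C$ denote positive constants which depend only on the model and on $\kappa$. We will often use that $\Gamma((1+o(1))h+o(1))=\Gamma(h)+o(1)$, uniformly in $h\geq0$.

\section{The Decoupled Case}\label{sec:dec}

In this section we compare the process with a product of independent processes on small tori. Let $p^n_t(x,\cdot)$ be the density of $\mu_t^x$ with respect to $\pi_n$. We write $\|\mu-\nu\|_A$ for the total variation distance between the marginals on $A$, and $A^r$ for the set of sites within distance $r$ of $A$. Fix $\rho\geq 1$ such that the drift, or the update rule, at a site involves only the spins within distance $\rho$. A \emph{system} is a finite union of tori which evolve independently.

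The next lemma holds all that we need to know about the three dynamics. It is proved in Appendix \ref{ap:dyn}.

\begin{lemma}\label{basic}
For all large $n$ the following hold.
\begin{itemize}
\item[$i)$] $\sup_x\|p^n_1(x,\cdot)\|_{L^2(\pi_n)}\leq e^{Cn^d}$.
\item[$ii)$] $c\leq\lambda_n\leq C$.
\item[$iii)$] Suppose that two systems share a set $A$ and its neighborhood $A^r$. Suppose that their initial conditions agree on $A^r$ and that their drifts or update rules agree on $A^{r-\rho}$. If $r\geq C(1+t)$, then their laws $\mu,\mu'$ at time $t$ satisfy
\[
\|\mu-\mu'\|_A\leq|A^r\setminus A|\,e^{-r}.
\]
\end{itemize}
\end{lemma}

By item $i)$, $P_1$ is a Hilbert--Schmidt operator, so the spectrum is discrete, and the eigenfunctions are bounded. On the torus of side $m$ we define
\[
D_m(t)=\sup_x\|p^m_t(x,\cdot)-1\|^2_{L^2(\pi_m)} .
\]

\begin{lemma}\label{small}
For $m$ large and $t\geq C\ln m$,
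\[
e^{-2\lambda_mt}\leq D_m(t)\leq m^Ce^{-2\lambda_mt},\qquad \sup_{x,y}|p^m_t(x,y)-1|\leq m^Ce^{-\lambda_mt}.
\]
\end{lemma}

\begin{proof}
If $\varphi$ is an eigenfunction for $\lambda_m$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eig}
e^{-\lambda_mt}\|\varphi\|_\infty\leq D_m(t)^{1/2}\|\varphi\|_2 .
\end{equation}
This proves the lower bound. Let $q=1+e^{-4t/\kappa}$. By hypercontractivity (Theorem \ref{semigroup}) and interpolation between $L^1$ and $L^2$,
\[
\|p^m_{1+t}(x,\cdot)\|_2\leq\|p^m_1(x,\cdot)\|_q\leq\exp\big(Cm^d(q-1)\big).
\]
Hence $D_m(C\ln m)\leq 1$, and the spectral gap gives the upper bound. Finally, $|p^m_t(x,y)-1|\leq D_m(t/2)$ by reversibility.
\end{proof}

\begin{definition}[Boxes and Cores]\label{boxes}
A triple $(s,m,n)$ is \emph{admissible} if $s$ is large, $s^6\leq m\leq\sqrt n$ and $n\leq e^s$. Put $r=\lfloor s^3\rfloor$ and $k=\lfloor n/m\rfloor$. Place in $\Lambda_n$ a grid of $k^d$ disjoint boxes of side $m$. The \emph{core} of a box is the concentric box of side $m-2r$. We denote by $A_z$ the union of the cores after the grid has been translated by $z\in\Lambda_n$.
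\end{definition}

The corridors, that is, the sites outside $A_z$, occupy a fraction of $\Lambda_n$ which is at most
\begin{equation}\label{thin}
d\,(m/n+2r/m)\leq Cs^{-3}.
\end{equation}
Given $x$ and $z$, turn each translated box into a torus of side $m$. Run the dynamics independently on these tori, starting from the restrictions of $x$. Let $\mu'_t$ be the law at time $t$, and let $\pi'$ be the product of the copies of $\pi_m$. On $A_z$, the density of $\mu'_t$ with respect to $\pi'$ is a product $\prod_j(1+g_j)$ over the boxes. The function $g_j$ involves only the spins of the $j$-th core, and it depends on $x$ only through the $j$-th box. Since $g_j$ is a conditional expectation of $p^m_t-1$, for $t\geq C\ln m$ we have
\begin{equation}\label{gj}
\|g_j\|_\infty\leq m^Ce^{-\lambda_mt},\qquad S^x_z(t):=\sum_j\pi'(g_j^2)\leq k^dD_m(t).
\end{equation}

\begin{lemma}[Decoupling]\label{decouple}
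If $(s,m,n)$ is admissible and $t\leq s^2$, then for all $x$ and $z$,
\[
\|\mu^x_t-\mu'_t\|_{A_z}+\|\pi_n-\pi'\|_{A_z}\leq e^{-cs^2}.
\]
\end{lemma}

\begin{proof}
The first term is at most $n^de^{-r}$ by item $iii)$ of Lemma \ref{basic}. At the time $t=s^2$, Lemma \ref{small} gives $\tv{\mu_t'-\pi'}\leq k^dm^Ce^{-\lambda_ms^2}$. Thus $\|\mu^x_{s^2}-\pi'\|_{A_z}\leq e^{-cs^2}$ for every $x$. Integrating $x$ with respect to $\pi_n$ bounds the second term.
\end{proof}

We can now describe what is seen in the cores. Let $H^x_z(t)=\Ent\pi_n(p_t^n(x,\cdot)|A_z)$ be the relative entropy of the marginals on $A_z$.

\begin{proposition}[The Decoupled Case]\label{cores}
Let $s=\ln n$. Uniformly in $x$, $z$, $m\in[s^6,s^{20}]$ and $t\in[\frac12(\ln s)^2,s^2]$,
\[
\|\mu^x_t-\pi_n\|_{A_z}=\Gamma\big(\tfrac12S^x_z(t)\big)+o(1)=\Gamma\big(H^x_z(t)\big)+o(1).
\]
\end{proposition}

\begin{proof}
By \eqref{gj}, $\max_j\|g_j\|_\infty\to0$. The first equality follows from Lemmas \ref{decouple} and \ref{product}. If $S^x_z(t)\leq\ln n$, Lemmas \ref{product} and \ref{entropy} give $H^x_z(t)=(\frac12+o(1))S^x_z(t)+o(1)$. Here the hypothesis of Lemma \ref{entropy} on the true marginals follows from item $i)$ of Lemma \ref{basic}. If $S^x_z(t)>\ln n$, the distance tends to one, and then $H^x_z(t)\to+\infty$ by Theorem \ref{pinsker}. In both cases the second equality holds.
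\end{proof}

\section{The Interacting Case}\label{sec:int}

The following estimate is the heart of the paper. It says that whatever cannot be seen on the translates of a set of density close to one disappears very quickly.

\begin{proposition}[Removing the Corridors]\label{corridor}
Let $A\subset\Lambda_n$, and let $\theta>0$ satisfy $\theta\geq\kappa|\Lambda_n\setminus A|/n^d$.
\begin{itemize}
\item[$i)$] For $f\geq0$ and for $u\in L^2(\pi_n)$,
\begin{align*}
\Ent f&\leq\max_z\Ent\pi_n(f|A+z)+\theta\,\cE(\sqrt f),\\
\Var u&\leq\max_z\Var\pi_n(u|A+z)+\theta\,\cE(u).
\end{align*}
\item[$ii)$] For $\delta>0$ and $0\leq f\in L^2(\pi_n)$,
\[
\Ent P_\delta f\leq\sup_{0\leq t\leq\delta}\max_z\Ent\pi_n(P_tf|A+z)+2^{1-\delta/\theta}\Ent f .
\]
The same holds with $\Var$ in place of $\Ent$, for $f$ of any sign.
\end{itemize}
\end{proposition}

\begin{proof}
Apply \eqref{LS} to $A+z$ and average over $z$. Each site lies outside $A+z$ for a fraction $|\Lambda_n\setminus A|/n^d$ of the values of $z$, and this gives the first inequality. For the second one, take $f=1+\eta u$ with $u$ bounded, let $\eta\to0$, and extend by truncation.

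For item $ii)$, let $h(t)=\Ent P_tf$ and let $M$ be the supremum in the statement. The function $h$ does not increase. If $t+\theta\leq\delta$, item $i)$ and Theorem \ref{semigroup} give
\[
h(t+\theta)-M\leq\frac1\theta\int_t^{t+\theta}(h(v)-M)\,dv\leq\int_t^{t+\theta}\cE(\sqrt{P_vf})\,dv\leq h(t)-h(t+\theta).
\]
That is, $h(t+\theta)-M\leq\frac12(h(t)-M)$. We iterate this $\lfloor\delta/\theta\rfloor$ times. The proof for the variance is identical.
\end{proof}

By \eqref{thin}, for the sets $A_z$ we may take $\theta=Cs^{-3}$. With $\delta=1/s$, the factor $2^{1-\delta/\theta}$ is then at most $e^{-cs^2}$.

\begin{proof}[Proof of Theorem \ref{any}]
Take $s=\ln n$, $\delta=\delta_n$ and any $m\in[s^6,s^{20}]$. For $t\geq s^2-1$ all the terms of the statement tend to zero by Lemma \ref{small}. So we assume that $t\leq s^2-1$.

By Lemma \ref{basic}, $H^x_n(t)\leq Cn^d$. Item $ii)$ of Proposition \ref{corridor} therefore gives
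\begin{equation}\label{key}
H^x_n(t+\delta)\leq\sup_{t\leq v\leq t+\delta}\max_zH^x_z(v)+o(1).
\end{equation}
By Proposition \ref{cores}, $\Gamma(H_z^x(v))\leq\dist^x_n(v)+o(1)\leq\dist^x_n(t)+o(1)$ for these $v$. This proves the lower bound.

The upper bound is trivial if $H^x_n(t-\delta)>s$. Otherwise, by Theorem \ref{semigroup}, there is $v\in[t-\delta,t]$ such that $f=p^n_v(x,\cdot)$ satisfies $\cE(\sqrt f)\leq s/\delta=s^2$. By item $i)$ of Proposition \ref{corridor}, there is $z$ such that $\bar f=\pi_n(f|A_z)$ satisfies
\[
\mathcal H(f\pi_n|\bar f\pi_n)=\Ent f-\Ent\bar f\leq C/s .
\]
Moreover $\tv{\bar f\pi_n-\pi_n}=\|\mu^x_v-\pi_n\|_{A_z}$. Pinsker's inequality and Proposition \ref{cores} yield
\[
\dist_n^x(t)\leq\dist^x_n(v)\leq\Gamma(H^x_z(v))+o(1)\leq\Gamma(H^x_n(t-\delta))+o(1).\qedhere
\]
\end{proof}

For the worst initial condition, the distance can be read from a single small torus.

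\begin{proposition}[Worst Initial Condition]\label{worst}
Let $s=\ln n$. Uniformly in $m\in[s^6,s^{20}]$ and $t\in[2(\ln s)^2,s^2-1]$,
\[
\Gamma\big(\tfrac12k^dD_m(t)\big)-o(1)\leq\dist_n(t)\leq\Gamma\big(\tfrac12k^dD_m(t-2\delta_n)\big)+o(1).
\]
\end{proposition}

\begin{proof}
For the upper bound, apply in turn Theorem \ref{any}, inequality \eqref{key} at the time $t-2\delta_n$, Proposition \ref{cores} and \eqref{gj}.

For the lower bound, choose $y\in\mathbb S^{\Lambda_m}$ such that $u=p^m_t(y,\cdot)-1$ satisfies $\Var u\geq(1-1/s)D_m(t)$. The function $u$ is the image under $P_{t/2}$ of a function of norm at most one in $L^2$. Let $M\geq1$ be a constant larger than every $2\lambda_m$. Splitting the spectrum at $M$, we get
\[
\cE(u)\leq M\Var u+\sup_{v\geq M}ve^{-vt}\leq 2MD_m(t).
\]
Apply item $i)$ of Proposition \ref{corridor} on $\Lambda_m$, with $A$ equal to the core. After translating $y$, we obtain $\Var\pi_m(u|A)\geq(1-o(1))D_m(t)$. Let $x$ coincide with $y$ in each of the $k^d$ boxes. Then $S^x_0(t)\geq(1-o(1))k^dD_m(t)$, and Proposition \ref{cores} concludes the proof.
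\end{proof}

\begin{corollary}[Convergence of the Gaps]\label{gaps}
There is $\lambda>0$ such that $|\lambda_m-\lambda|\leq Cm^{-1/7}$.
\end{corollary}

\begin{proof}
By Proposition \ref{worst} and Lemma \ref{small}, the first time at which $\dist_n\leq1/2$ equals $\frac d{2\lambda_m}\ln n+O(\ln\ln n)$ for every $m\in[\ln^6n,\ln^{20}n]$. This time does not depend on $m$. Given a large $m$, take $n=\lfloor\exp(m^{1/6})\rfloor$. We find $|\lambda_m-\lambda_{m'}|\leq Cm^{-1/7}$ for $m\leq m'\leq m^2$. It remains to sum these bounds along $m,m^2,m^4,\dots$
\end{proof}

\section{The Linearized Case}\label{sec:lin}

Lemma \ref{small} determines $D_m(t)$ only up to a power of $m$. To find the profile we need the limit of
\[
F_m(t)=m^{-d}e^{2\lambda_mt}D_m(t).
\]
By the definition of the spectral gap, $F_m$ does not increase with $t$. We will compare different tori at times so large that all the densities are close to one. The contributions of the boxes then simply add up.

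A \emph{rectangle} over two disjoint sets $K_1,K_2\subset\Lambda_n$ is a family of four configurations $x^{\alpha\beta}$, with $\alpha,\beta\in\{0,1\}$, whose spins depend only on $\alpha$ in $K_1$, only on $\beta$ in $K_2$, and on neither elsewhere. We write
\[
\square h=h(x^{00})-h(x^{10})-h(x^{01})+h(x^{11}).
\]

\begin{lemma}[First Order Approximation]\label{linear}
Let $(s,m,n)$ be admissible, with $n\leq e^{\sqrt s}$.
\begin{itemize}
\item[$i)$] $D_n(s)\leq(1+1/s)\,k^dD_m(s-1/s)$.
\item[$ii)$] If $K_1$ and $K_2$ are at distance at least $m$, then $|\square P_sh|\leq e^{-3\lambda s/2}\|h\|_\infty$ for every rectangle over them and every bounded $h$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $z$ and $t\in[s-1/s,s]$. Put $f=\pi_n(p^n_t(x,\cdot)|A_z)$ and $f'=\prod_j(1+g_j)$. By \eqref{gj} and Corollary \ref{gaps}, $\sum_j\|g_j\|_\infty\leq e^{-0.9\lambda s}$. Hence $f'\leq2$, and also $p^n_t\leq2$ by Lemma \ref{small}. Lemma \ref{decouple} shows that $\pi_n(|f-f'|)\leq Ce^{-cs^2}$. Since both functions are bounded, it follows, with a smaller $c$, that
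\begin{equation}\label{ff}
\|f-f'\|_{L^2(\pi_n)}\leq e^{-cs^2}.
\end{equation}

Using Lemma \ref{decouple} again,
\[
\Var f\leq\pi'\big((f'-1)^2\big)+Ce^{-cs^2}\leq\exp\big(k^dD_m(s-1/s)\big)-1+Ce^{-cs^2}.
\]
The quantity $k^dD_m(s-1/s)$ lies between $e^{-Cs}$ and $e^{-cs}$. So item $i)$ follows from item $ii)$ of Proposition \ref{corridor}, applied to the variance of $p^n_{s-1/s}(x,\cdot)$ with $\delta=1/s$.

Now let $\square$ act on the initial condition. No box meets both $K_1$ and $K_2$, so $\square g_j=0$ for every $j$. Also $|f'-1-\sum_jg_j|\leq e^{-1.8\lambda s}$. By \eqref{ff}, $\|\square f\|_2\leq5e^{-1.8\lambda s}$. We apply item $ii)$ of Proposition \ref{corridor} to the centered function $\square p^n_{s-1/s}$, and obtain $\|\square p^n_s\|_2\leq6e^{-1.8\lambda s}$. This proves item $ii)$.
\end{proof}

Item $ii)$ says that the joint effect of two distant perturbations decays strictly faster than $e^{-\lambda s}$. An eigenfunction for $\lambda_n$ can therefore contain almost no such effect. This leads to the following lower bound.

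\begin{proposition}[The Slowest Mode is Extensive]\label{extensive}
For all large $n$ and all $t>0$, we have $F_n(t)\geq c$.
\end{proposition}

\begin{proof}
The eigenspace of $\lambda_n$ has finite dimension and is invariant under translations. So it contains a complex eigenfunction $\varphi$ which each translation multiplies by a number of modulus one. We normalize it so that
\[
\sup\{|\varphi(x)-\varphi(x')|:\ x\text{ and }x'\text{ differ at one site}\}=1 .
\]
By \eqref{eig}, it is enough to prove that $\|\varphi\|_\infty\geq cn^d$ and $\|\varphi\|_2^2\leq Cn^d$. We may assume that $\lambda_n\leq5\lambda/4$.

Let $\omega(\ell)$ be the supremum of $|\square\varphi|$ over all sites $i$ and all rectangles over $\{i\}$ and $\Lambda_n\setminus B(i,\ell)$. The function $\omega$ does not increase, and it vanishes for $\ell\geq n$.

\smallskip
\emph{Step 1: there is $\ell_*$, independent of $n$, such that $\omega(\ell)\leq\ell^{-2d}$ for $\ell\geq\ell_*$.}
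On a torus of large side $L$, we will use item $ii)$ of Lemma \ref{linear} with $s=\ln^2L$ and $m=\lceil s^6\rceil$. It applies to sets at distance at least $\ln^{13}L$.

First take $L=n$ and $\ell_1=\lceil\ln^{13}n\rceil$. Since $\varphi=e^{\lambda_ns}P_s\varphi$ and $\|\varphi\|_\infty\leq n^d$,
\begin{equation}\label{start}
\omega(\ell_1)\leq n^de^{-\lambda s/4}\leq\min\big\{\exp(-\ell_1^{1/13}),\,n^{-2d}\big\}.
\end{equation}

Next let $\ell\leq\ell_1$ be large, and put $L=7\ell$, $s=\ln^2L$ and $\ell'=\lceil\ln^{13}L\rceil$. Consider a rectangle over $\{i\}$ and $\Lambda_n\setminus B(i,\ell')$. Fix a spin value $o$. Let $\varphi_r(x)$ be the value of $\varphi$ after the spins of $x$ in $B(i,r)$ have been replaced by $o$. The difference $\varphi-\varphi_\ell$ is a sum of $(2\ell+1)^d$ one-site differences. Each of them changes by at most $\omega(\ell)$ when the spins outside $B(i,2\ell)$ are replaced by $o$. Consequently
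\[
\varphi=h+\varphi_\ell+R,\qquad\|h\|_\infty\leq C\ell^d,\qquad\|R\|_\infty\leq C\ell^d\omega(\ell),
\]
where $h$ depends only on the spins in $B(i,2\ell)$.

To estimate $\square P_sh$, we replace $\Lambda_n$ by a torus of side $L$ around $i$. Item $iii)$ of Lemma \ref{basic}, with $r=\ell$, and Lemma \ref{linear} give
\[
|\square P_sh|\leq C\ell^d\big(e^{-3\lambda s/2}+e^{-\ell/2}\big).
\]
Up to a constant, $\varphi_\ell$ is the finite sum $\sum_{r\geq\ell}(\varphi_r-\varphi_{r+1})$. The $r$-th term is bounded by $Cr^{d-1}$ and depends only on the spins in $A=\Lambda_n\setminus B(i,r)$. The set $A^r$ does not contain $i$. If $x$ and $x'$ differ only at $i$, item $iii)$ of Lemma \ref{basic} therefore gives
\[
|P_s\varphi_\ell(x)-P_s\varphi_\ell(x')|\leq\sum_{r\geq\ell}Cr^{2d-1}e^{-r}\leq Ce^{-\ell/2}.
\]
Using $\varphi=e^{\lambda_ns}P_s\varphi$ once more, we arrive at
\[
\omega(\ell')\leq C\ell^de^{5\lambda s/4}\big(e^{-3\lambda s/2}+e^{-\ell/2}+\omega(\ell)\big).
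\]
Hence there is $\ell_*\geq10$, independent of $n$, such that for $\ell_*\leq\ell\leq\ell_1$ we have $\ell'<\ell$ and
\[
\omega(\ell)\leq\exp(-\ell^{1/13})\quad\Longrightarrow\quad\omega(\ell')\leq e^{-\lambda s/8}\leq\min\big\{\exp(-(\ell')^{1/13}),\,\ell^{-2d}\big\}.
\]
Starting from \eqref{start}, we iterate $\ell_{j+1}=\ell_j'$ until the sequence falls below $\ell_*$. For $\ell_{j+1}\leq\ell\leq\ell_j$ we get $\omega(\ell)\leq\omega(\ell_{j+1})\leq\ell_j^{-2d}\leq\ell^{-2d}$. The range $\ell\geq\ell_1$ is covered by \eqref{start}.

\smallskip
\emph{Step 2: the supremum.} Choose $y$ and $y'$, differing only at the origin, with $|\varphi(y')-\varphi(y)|\geq0.9$. Moving this pair to a site $j$ multiplies the difference by a number of modulus one. By the pigeonhole principle, there are at least $cn^d$ sites $j$ whose balls $B(j,\ell_*)$ are disjoint and whose multipliers lie in a common arc of length $\pi/4$. Start from a configuration which agrees, on each of these balls, with the corresponding translate of $y$. Switch the central spins one after another to their value in $y'$. Each switch changes $\varphi$ by the translated difference, up to an error of at most $\omega(\ell_*)\leq0.01$. The total change has modulus at least $cn^d$. Hence $\|\varphi\|_\infty\geq cn^d$.

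\smallskip
\emph{Step 3: the variance.} Replacing the spins by $o$ one at a time, we write $\varphi$ as a constant plus $\sum_i\psi_i$, where $|\psi_i|\leq1$. For every $\ell$, the function $\psi_i$ is within $\omega(\ell)$ of a function of the spins in $B(i,\ell)$ which is bounded by one.

Let $i$ and $j$ be at distance between $10\ell$ and $10\ell+9$, with $\ell$ large. We repeat the proof of Lemma \ref{decouple} with two tori of side $5\ell$, with $r=\ell$ and with time $c\ell$. It shows that the marginal of $\pi_n$ on $B(i,\ell)\cup B(j,\ell)$ is within $e^{-c\ell}$ of a measure under which the two balls are independent. Therefore
\[
|\Cov(\psi_i,\bar\psi_j)|\leq C\big(\omega(\ell)+e^{-c\ell}\big)\leq C\ell^{-2d}.
\]
This is summable in $j$, so $\|\varphi\|_2^2\leq Cn^d$.
\end{proof}

\begin{proposition}[The Constant]\label{constant}
Let $\mathcal R=\{(m,t):t^{15}\leq m\leq t^{20}\}$. The limit
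\[
c_*^2=\lim_{t\to+\infty,\ (m,t)\in\mathcal R}m^{-d}e^{2\lambda_mt}D_m(t)
\]
exists and belongs to $]0,+\infty[$.
\end{proposition}

\begin{proof}
Let $(m,t)$ and $(n,t')$ belong to $\mathcal R$, with $t$ large and $t^3\leq t'\leq t^9$. Lemma \ref{linear} applies with $s=t+1$. By Corollary \ref{gaps}, $|\lambda_n-\lambda_m|s\leq C/t$. Hence
\[
F_n(t')\leq F_n(s)\leq(1+C/t)F_m(s-1/s)\leq(1+C/t)F_m(t).
\]
Any $t'\geq t^3$ can be reached from $t$ by finitely many steps of this kind, and the product of the corresponding factors is at most $1+C/t$. Thus the upper limit of $F$ along $\mathcal R$ is at most $(1+C/t)F_m(t)$, for every $(m,t)\in\mathcal R$ with $t$ large. It is therefore finite and equal to the lower limit. It is positive by Proposition \ref{extensive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The gaps converge by Corollary \ref{gaps}. Take $m=\lceil\ln^{16}n\rceil$ and $t=t_n+b/\lambda+o(1)$. For large $n$ we have $(m,t)\in\mathcal R$. Moreover $(\lambda_m-\lambda)t\to0$ and $km/n\to1$. By Proposition \ref{constant},
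\[
k^dD_m(t)=(km)^de^{-2\lambda_mt}F_m(t)\longrightarrow c_*^2e^{-2b}.
\]
Proposition \ref{worst} gives $\dist_n(t)\to\Gamma(\frac12c_*^2e^{-2b})$, which is the first limit. By Theorem \ref{any},
\[
\dist_n(t+\delta_n)-o(1)\leq\Gamma\big(\sup_xH^x_n(t)\big)\leq\dist_n(t-\delta_n)+o(1).
\]
The second limit follows because $\Gamma$ is continuous and strictly increasing.
\end{proof}

\section{Double Well Potential}\label{sec:dw}

Let $J>0$, and consider equation \eqref{sde} with
\[
U(x)=\sum_i\Big(\frac{x_i^4}4-\frac{x_i^2}2\Big)+\frac J2\sum_{i\sim j}(x_i-x_j)^2,
\]
where the second sum runs over nearest neighbors. This is the lattice Allen--Cahn equation, or dynamical $\varphi^4$ model. Its susceptibility is
\[
\chi(\epsilon)=\sup_n\sum_{j\in\Lambda_n}\pi_n(x_0x_j).
\]
The condition $\chi(\epsilon)<+\infty$ describes the high temperature phase. It holds for every $\epsilon>0$ when $d=1$, and for every $\epsilon$ above the critical value when $d\geq2$; see \cite{ABF} for the sharpness of the transition.

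\begin{theorem}[Double Well]\label{dw}
If $\chi(\epsilon)<+\infty$, then the conclusions of Theorems \ref{main} and \ref{any} hold.
\end{theorem}

In particular, a long chain of coupled double wells has a global profile cut-off at every noise level, although a single double well has only a local one.

\begin{proof}
We must check \eqref{LS}. This is essentially due to R. Bauerschmidt \& B. Dagallier \cite{BD1}. We recall the argument, in the form of \cite{CE}, to show that it is uniform in the boundary condition.

Let $\nu$ be the conditional law of the spins outside $A$ given those in $A$. It is a ferromagnetic $\varphi^4$ measure with an external field. For $t\geq0$ and any vector $h$, let $\nu_{t,h}\propto e^{h\cdot x-t|x|^2/2}\nu$. By Theorem \ref{correlation},
\[
0\leq\Cov_{\nu_{t,h}}(x_i,x_j)\leq\pi_n(x_ix_j).
\]
So the covariance matrix has norm at most $\chi=\chi(\epsilon)$ for every $h$. In other words, the logarithm of the Laplace transform of $\nu_{t,h}$ has Hessian at most $\chi$. The variational formula for the entropy then gives, for $f>0$,
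\begin{equation}\label{stab}
|\Cov_{\nu_{t,h}}(f,x)|^2\leq2\chi\,\nu_{t,h}(f)\Ent_{\nu_{t,h}}f .
\end{equation}

Let $X$ have law $\nu$, let $W$ be an independent Brownian motion, and put $\nu_t=\nu_{t,tX+W_t}$. This is the conditional law of $X$ given $(vX+W_v)_{v\leq t}$. The process $M_t=\nu_t(f)$ is a martingale with $d\langle M\rangle_t=|\Cov_{\nu_t}(f,x)|^2dt$. It\^o's formula for $M\ln M$ and \eqref{stab} yield
\[
\frac d{dt}\E\Ent_{\nu_t}f\geq-\chi\,\E\Ent_{\nu_t}f .
\]
At the time $T=1+2/\epsilon$, the potential of $\nu_T$ has Hessian at least $1$. By the Bakry--\'Emery criterion \cite{BGL}, $\Ent_{\nu_T}f\leq2\nu_T(|\nabla\sqrt f|^2)$. Hence $\Ent_\nu f\leq2e^{\chi T}\nu(|\nabla\sqrt f|^2)$. Integrating over the spins in $A$ proves \eqref{LS}.
\end{proof}

\begin{remark}[Ising Model]
For ferromagnetic Ising models with bounded couplings and any external field, the logarithmic Sobolev constant is bounded in terms of the susceptibility at zero field \cite{BD2}. A boundary condition acts as an external field. Hence \eqref{LS} holds, and so do Theorems \ref{main} and \ref{any}, for the Ising model in every dimension and at every temperature above the critical one.
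\end{remark}

\begin{remark}[Other Models]
The theorems apply to Potts, $XY$ and Heisenberg spins throughout the strong spatial mixing region \cite{SZ}. We used \eqref{LS} only for $A=\emptyset$ and for unions of cores. All the lengths in the proofs can be rounded to multiples of a fixed integer $\ell_0$. So, along the multiples of $\ell_0$, it suffices to have \eqref{LS} for sets made of cubes of a grid of mesh $\ell_0$. This is the form given by the mixing condition of \cite{MO}, which the planar Potts model satisfies at every temperature above the critical one \cite{Al,BDC,MOS}. We make no claim at criticality, in the presence of phase coexistence, or for conservative dynamics.
\end{remark}

\appendix

\section{Properties of the Total Variation Distance and the Entropy}\begin{lemma}\label{product}
Let $\pi'$ be a product probability measure. Let $g_j$ be a centered function of the $j$-th factor, with $|g_j|\leq\eta$. Put $f'=\prod_j(1+g_j)$ and $S=\sum_j\pi'(g_j^2)$. Then $\pi'((f')^2)\leq e^S$. Moreover, as $\eta\to0$, uniformly in all the other data,
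\[
\mathcal H(f'\pi'|\pi')=(1+O(\eta))\,S/2,\qquad\tv{f'\pi'-\pi'}=\Gamma(S/2)+o(1).
\]
\end{lemma}

\begin{proof}
The first two claims follow from independence and Taylor's formula. Under $\pi'$, the variable $\ln f'$ is a sum of independent terms bounded by $2\eta$. Its mean is $-(1+O(\eta))S/2$ and its variance is $(1+O(\eta))S$. The distance equals $\pi'((1-f')_+)$. Along a subsequence we may assume that $S\to\sigma^2\in[0,+\infty]$. If $\sigma<+\infty$, Lindeberg's theorem shows that the distance tends to $\E(1-e^{\sigma Z-\sigma^2/2})_+=\Gamma(\sigma^2/2)$, where $Z$ is standard Normal. If $\sigma=+\infty$, then $f'\to0$ in probability and the distance tends to one.
\end{proof}

\begin{lemma}\label{entropy}
Let $\mu=e^g\pi$ and $\mu'=e^{g'}\pi'$, where all four are probability measures on the same space. Suppose that
\[
\tv{\mu-\mu'}+\tv{\pi-\pi'}\leq e^{-c\ln^2n},\qquad\pi(e^{2g})\leq e^{Cn^d},\qquad\pi'(e^{2g'})\leq n .
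\]
Then $\mathcal H(\mu|\pi)-\mathcal H(\mu'|\pi')\to0$ as $n\to\infty$, uniformly.
\end{lemma}

\begin{proof}
Put $K=\ln^{3/2}n$ and $\zeta=e^{-c\ln^2n}$. Since $\pi(g>K)\leq e^{-K}$, the Cauchy--Schwarz inequality gives
\[
\mu(g>K)\leq\zeta+\mu'(g>K)\leq\zeta+\sqrt{n(e^{-K}+\zeta)} .
\]
This is smaller than any power of $1/n$. From $\mu(e^g)\leq e^{Cn^d}$ we get $\mu(g_+^2)\leq Cn^{2d}$. Hence $\mu(g\mathbf 1_{g>K})\to0$. Let $g_K$ be $g$ truncated to $[-K,K]$. By the variational formula,
\[
\mathcal H(\mu|\pi)\leq\mu(g_K)+o(1)\leq\mu'(g_K)+o(1)\leq\mathcal H(\mu'|\pi')+\ln\pi'(e^{g_K})+o(1).
\]
Finally, $\pi'(e^{g_K})\leq1+e^{-K}+e^K\zeta\to1$. For the opposite inequality we exchange the roles of the two pairs. In that case $\mu'(g'\mathbf 1_{g'>K})\to0$ follows directly from $\mu'(g'>v)\leq ne^{-v}$.
\end{proof}

\section{Quantitative Behavior of the Dynamics}\label{ap:dyn}

In case $a)$, the hypothesis on $V$ gives
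\begin{equation}\label{diss}
(u-v)(V'(u)-V'(v))\geq c(u-v)^4-C(u-v)^2,\qquad uV'(u)\geq cu^4-C .
\end{equation}
Consider any finite family of coordinates $\xi_i$ with deterministic initial values, each solving an equation $d\xi_i=(-V'(\xi_i)+\beta_i)dt+\sqrt\epsilon\,dW_i$. Suppose that $|\beta_i|$ is at most $C$ times one plus the sum of a bounded number of the $|\xi_j|$. By It\^o's formula and \eqref{diss}, the function $y(t)=\max_i\E\xi_i(t)^2$ satisfies $y'\leq C-cy^2$ almost everywhere. Hence, whatever the initial values,
\begin{equation}\label{moment}
\max_i\E\,\xi_i(t)^2\leq C(1+1/t).
\end{equation}

\begin{proof}[Proof of Lemma \ref{basic}]
$i)$ In case $c)$ we have $\min_x\pi_n(x)\geq e^{-Cn^d}$, which suffices. In case $b)$, the squared diameter of $\mathbb S^{\Lambda_n}$ is $Cn^d$. Theorem \ref{harnack} then gives
\begin{equation}\label{ultra}
(P_1f(x))^2\leq e^{Cn^d}P_1(f^2)(y)\qquad\text{for all }x,y .
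\end{equation}
In case $a)$, drive the solutions from $x$ and $y$ by the same noise. By \eqref{diss}, their squared distance $q$ satisfies $q'\leq Cq-cq^2/n^d$. So $q(1/2)\leq Cn^d$, and Theorem \ref{harnack} on the remaining time $1/2$ gives \eqref{ultra} again. Integrating \eqref{ultra} in $y$ with respect to $\pi_n$ proves the claim by duality.

$ii)$ The lower bound follows from \eqref{LS} with $A=\emptyset$. For the upper bound, test the Poincar\'e inequality on a fixed non-constant Lipschitz function of the spin $x_0$. Its energy is bounded. Its conditional variance given the other spins is a positive continuous function of finitely many of them. These spins are tight under $\pi_n$, by compactness or by \eqref{moment}. So its variance is bounded below.

$iii)$ In case $c)$, use the same clocks and the same randomness for the updates in $A^r$. A disagreement can reach $A$ only along a chain of $j=\lfloor r/(3\rho)\rfloor$ successive updates, with steps of length at most $\rho$, which starts in $A^r\setminus A$. The expected number of such chains is at most $|A^r\setminus A|(Ct)^j/j!$, and this proves the claim.

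In case $a)$, let $X$ and $X'$ be the two processes, with the same Brownian motions on $A^r$. We define a process $Y$ on the first system. For $i\in A^{r/2}$ we put $Y_i=X'_i$. The other coordinates of $Y$ solve the equations of the first system, with its initial condition. Let $u_j(t)$ be the maximum of $\|Y_i(t)-X'_i(t)\|_{L^2}$ over $i\in A^{r-j\rho}$. Since $V''$ is bounded below and the interaction drift is Lipschitz,
\[
u_j(t)\leq C\int_0^tu_{j-1}(v)\,dv .
\]
By \eqref{moment}, applied to the coordinates of $X'$ and $Y$ together, $u_0(t)\leq C(1+t^{-1/2})$. Thus $u_j(t)\leq C^j(1+t)^j/(j-1)!$. For $j=\lfloor r/(3\rho)\rfloor$ and $r\geq C(1+t)$, this is at most $e^{-2r}$.

Now $Y$ solves the equation of $X$ with an additional adapted drift. This drift vanishes except at the sites of $A^{r/2}$ which are within distance $\rho$ of its complement. These sites lie in $A^r\setminus A$, and there the drift is at most $Ce^{-2r}$ in $L^2$. By Girsanov's theorem, the relative entropy of the law of $Y$ on $[0,t]$ with respect to the law of $X$ is at most $Ct|A^r\setminus A|e^{-4r}$. Since $Y=X'$ on $A$, Pinsker's inequality proves the claim.

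In case $b)$, embed $\mathbb S$ isometrically in a Euclidean space, and write the dynamics as It\^o equations with Lipschitz coefficients. Define $Y$ and $u_j$ as before. Now $u_0\leq C$, and It\^o's formula gives $u_j(t)^2\leq C\int_0^tu_{j-1}(v)^2dv$. The additional drift is tangent to $\mathbb S$, so Girsanov's theorem applies in the same way.
\end{proof}

\section{Tools}

\begin{theorem}[Entropy Inequalities]\label{pinsker}
For probability measures $\mu$ and $\nu$,
\[
\tv{\mu-\nu}^2\leq\tfrac12\mathcal H(\mu|\nu),\qquad1-\tv{\mu-\nu}\geq\tfrac12e^{-\mathcal H(\mu|\nu)} .
\]
These are the inequalities of Pinsker and of Bretagnolle and Huber. Moreover, $\mathcal H(\mu|\nu)$ is the supremum of $\mu(g)-\ln\nu(e^g)$ over bounded $g$.
\end{theorem}

\begin{theorem}[Dissipation and Hypercontractivity, \cite{BGL,DS}]\label{semigroup}
For a reversible Markov semigroup and $f\in L^2$,
\[
\Var f-\Var P_tf=2\int_0^t\cE(P_vf)\,dv,\qquad\Ent f-\Ent P_tf\geq4\int_0^t\cE(\sqrt{P_vf})\,dv ,
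\]
where $f\geq0$ in the second relation. If $\Ent f\leq\kappa\cE(\sqrt f)$ for all $f\geq0$, then $\|P_tf\|_2\leq\|f\|_q$ for $q=1+e^{-4t/\kappa}$.
\end{theorem}

\begin{theorem}[Harnack Inequality, \cite{Wa}]\label{harnack}
Consider the generator $\frac\epsilon2\Delta-\nabla U\cdot\nabla$ on a complete connected Riemannian manifold, with $\mathrm{Ric}+\frac2\epsilon\nabla^2U\geq-K$. There is $C=C(K,t,\epsilon)$, independent of the dimension, such that $(P_tf(x))^2\leq P_t(f^2)(y)\,e^{C\operatorname{dist}(x,y)^2}$ for every bounded $f$.
\end{theorem}

\begin{theorem}[Correlation Inequalities]\label{correlation}
Let $\nu_h$ be the probability measure on a finite dimensional Euclidean space with density proportional to
\[
\exp\Big(-\sum_i(gx_i^4+a_ix_i^2)+\sum_{i<j}J_{ij}x_ix_j+h\cdot x\Big),\qquad g>0,\quad J_{ij}\geq0 .
\]
Then $0\leq\Cov_{\nu_h}(x_i,x_j)\leq\nu_0(x_ix_j)$ for every $h$. Moreover, $\nu_0(x_ix_j)$ is non-decreasing in the couplings $J$ and non-increasing in the coefficients $a$.
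\end{theorem}

The lower bound is the FKG inequality, and the monotonicity is the second inequality of Griffiths. The upper bound is the inequality of J. Ding, J. Song \& R. Sun \cite{DSS}, in the form given in \cite{BD1}.

\begin{thebibliography}{99}
\bibitem{ABF} M. Aizenman, D. Barsky \& R. Fern\'andez, \emph{The phase transition in a general class of Ising-type models is sharp}, J. Stat. Phys. 47 (1987).
\bibitem{AD} D. Aldous \& P. Diaconis, \emph{Shuffling cards and stopping times}, Amer. Math. Monthly 93 (1986).
\bibitem{Al} K. Alexander, \emph{On weak mixing in lattice models}, Probab. Theory Related Fields 110 (1998).
\bibitem{BGL} D. Bakry, I. Gentil \& M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.
\bibitem{BJ} G. Barrera \& M. Jara, \emph{Abrupt convergence for stochastic small perturbations of one dimensional dynamical systems}, J. Stat. Phys. 163 (2016); arXiv:1511.00003.
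\bibitem{BJ2} G. Barrera \& M. Jara, \emph{Thermalisation for small random perturbations of dynamical systems}, Ann. Appl. Probab. 30 (2020).
\bibitem{BLY} J. Barrera, B. Lachaud \& B. Ycart, \emph{Cut-off for $n$-tuples of exponentially converging processes}, Stochastic Process. Appl. 116 (2006).
\bibitem{BY} J. Barrera \& B. Ycart, \emph{Bounds for left and right window cutoffs}, ALEA 11 (2014).
\bibitem{BD1} R. Bauerschmidt \& B. Dagallier, \emph{Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{BD2} R. Bauerschmidt \& B. Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{BDC} V. Beffara \& H. Duminil-Copin, \emph{The self-dual point of the two-dimensional random-cluster model is critical for $q\geq1$}, Probab. Theory Related Fields 153 (2012).
\bibitem{CE} Y. Chen \& R. Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, arXiv:2203.04163.
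\bibitem{DGM} P. Diaconis, R. Graham \& J. Morrison, \emph{Asymptotic analysis of a random walk on a hypercube with many dimensions}, Random Structures Algorithms 1 (1990).
\bibitem{DS} P. Diaconis \& L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. 6 (1996).
\bibitem{DSS} J. Ding, J. Song \& R. Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields 186 (2023).
\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani \& M. Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. H. Poincar\'e Probab. Statist. 45 (2009).
\bibitem{La} H. Lacoin, \emph{The cutoff profile for the simple exclusion process on the circle}, Ann. Probab. 44 (2016).
\bibitem{LY} S. L. Lu \& H.-T. Yau, \emph{Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics}, Comm. Math. Phys. 156 (1993).
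\bibitem{LS1} E. Lubetzky \& A. Sly, \emph{Cutoff for the Ising model on the lattice}, Invent. Math. 191 (2013).
\bibitem{LS2} E. Lubetzky \& A. Sly, \emph{Cutoff for general spin systems with arbitrary boundary conditions}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{LS3} E. Lubetzky \& A. Sly, \emph{Information percolation and cutoff for the stochastic Ising model}, J. Amer. Math. Soc. 29 (2016).
\bibitem{MO} F. Martinelli \& E. Olivieri, \emph{Approach to equilibrium of Glauber dynamics in the one phase region II}, Comm. Math. Phys. 161 (1994).
\bibitem{MOS} F. Martinelli, E. Olivieri \& R. Schonmann, \emph{For 2-D lattice spin systems weak mixing implies strong mixing}, Comm. Math. Phys. 165 (1994).
\bibitem{Mi} R. Minlos, \emph{Invariant subspaces of the stochastic Ising high temperature dynamics}, Markov Process. Related Fields 2 (1996).
\bibitem{Pe} F. Pedrotti, \emph{Entropy-Wasserstein regularization, defective local concentration and a cutoff criterion beyond non-negative curvature}, arXiv:2601.13259.
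\bibitem{PS} F. Pedrotti \& J. Salez, \emph{The local product condition implies cutoff}, arXiv:2607.05345.
\bibitem{Sa} J. Salez, \emph{Cutoff for non-negatively curved diffusion processes}, arXiv:2501.01304.
\bibitem{SZ} D. Stroock \& B. Zegarli\'nski, \emph{The equivalence of the logarithmic Sobolev inequality and the Dobrushin--Shlosman mixing condition}, Comm. Math. Phys. 144 (1992); \emph{The logarithmic Sobolev inequality for discrete spin systems on a lattice}, Comm. Math. Phys. 149 (1992).
\bibitem{Wa} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields 109 (1997).
\end{thebibliography}

\end{document}
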